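\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{challenge}{Challenge}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\z}{{\boldsymbol z}}
\newcommand{\y}{{\boldsymbol y}}
\newcommand{\one}{{\boldsymbol 1}}
\newcommand{\tom}{\widetilde{\omega}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sparse}{\operatorname{sp}}
\newcommand{\terms}{\operatorname{terms}}
\newcommand{\rad}{\operatorname{rad}}

\title{Derandomizing Sparse Polynomial Factoring\\ for Small Coefficients}
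\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an integer polynomial in $n$ variables of individual degree at most~$d$. Let $B$ bound its \emph{length}, the sum of the absolute values of its coefficients. We give deterministic algorithms that, in time $\poly(n,d,B)$,
\begin{enumerate}
\item decide whether $f$ is irreducible,
\item compute all irreducible factors of $f$ of length at most $B$, whatever their degree,
\item compute all irreducible factors of constant degree with their multiplicities, and all irreducible factors of constant individual degree.
\end{enumerate}
A squarefree $f$ is factored completely in time polynomial in $n,d,B$ and the output size. For sparse polynomials with polynomially bounded coefficients, these are polynomial-time algorithms. The best previous bounds were quasi-polynomial for factors of constant degree and subexponential for the other tasks. Our bounds are polynomial in the magnitude of the coefficients, not in their bit length.

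We also show that if $f$ has $s$ terms, then a factor of individual degree $\delta$ has at most $s^{2\delta}B^2$ terms. The algorithms rest on the fact that $f\cdot\partial g/g$ is sparse for every factor $g$ of $f$, even when $g$ is dense.
\end{abstract}

\section{Introduction}

A polynomial is given in \emph{sparse representation} by listing its nonzero terms. With randomness, such a polynomial can be factored in time polynomial in the degree and in the sizes of the input and the output~\cite{GK85,KT90}. Identity testing and interpolation of sparse polynomials have been derandomized~\cite{KS01}, but factoring has not. Dutta, Sinhababu, and Thierauf~\cite[Challenge~2]{DST24} single out the following goal.

\begin{challenge}\label{ch:sparse}
Find the sparse irreducible factors of a sparse polynomial deterministically in polynomial time.
\end{challenge}

In this problem the degree is measured in unary. We meet the challenge over~$\Q$ when the coefficients of the input and of the factors sought are measured in unary as well. Throughout, $f\in\Z[z_1,\dots,z_n]$ has $s$ terms and individual degree at most~$d$. Its \emph{length} $L(f)$ is the sum of the absolute values of its coefficients. For example, $L(f)=s$ when all coefficients are $\pm1$.

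\paragraph{Low-degree factors.}
The main theorem of~\cite{DST24} reduces the computation of the factors of constant degree~$\delta$ to identity tests and divisibility tests. For sparse $f$, it gives time $(snd)^{\poly(\delta)\log s}$. Quasi-polynomial time was also obtained by Kumar, Ramanathan, and Saptharishi~\cite{KRS24}.

For factors of bounded \emph{individual} degree, Bhattacharjee, Kothary, Rai, and Saraf~\cite{BKRS26} compute in quasi-polynomial time a list that contains all such factors and possibly spurious entries. When $f$ itself has bounded individual degree, Chuyoon and Shpilka~\cite{CS26} find its sparse divisors in polynomial time. Its complete factorization takes quasi-polynomial time~\cite{BSV20,CS26}.

\paragraph{Divisibility testing.}
Forbes~\cite{For15} tests in quasi-polynomial time whether a polynomial of constant degree divides~$f$. No polynomial-time test was known for quadratic divisors, and no quasi-polynomial one for multilinear divisors~\cite{DST24,BKRS26}.

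\paragraph{Irreducibility projection.}
For general sparse factors, the reduction in~\cite{DST24} needs in addition a projection to two variables that preserves irreducibility. The best known deterministic algorithms for Challenge~\ref{ch:sparse}, and for testing irreducibility, come from the factorization of constant-depth circuits and take subexponential time~\cite{BKRSS25,BKRRSS26}. To our knowledge, none of the bounds above had been improved even for coefficients~$\pm1$.

\paragraph{Norms and logarithmic derivatives.}
We use two classical ideas. First, an integer polynomial of small Euclidean norm has few terms. This underlies Ljunggren's method~\cite{Lju60} and the algorithms of Filaseta, Granville, and Schinzel~\cite{FGS08} for univariate lacunary polynomials. Nahshon and Shpilka~\cite{NS23} bound the norms of cofactors of univariate sparse polynomials.

Second, a factor $g$ can be represented by the polynomial $f\cdot\partial g/g$, as in the work of Ruppert~\cite{Rup99} and Gao~\cite{Gao03}. The smallness of its coefficients is the basis of the version of van Hoeij's univariate factoring algorithm in~\cite{BHKS09}. We combine the two ideas in many variables.

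\subsection{Our results}

\paragraph{Sparse factors.}
Let $B\ge L(f)$. Our main result, Theorem~\ref{thm:main}, gives deterministic algorithms that
\begin{itemize}
\item test $f$ for irreducibility in time $\poly(n,d,B)$,
\item find all irreducible factors of length at most $B$ in time $\poly(n,d,B)$,
\item factor $f$ completely in time $(ndB)^{O(\mu)}\poly(S)$, where $\mu$ bounds the multiplicities and $S$ bounds the sparsity of the irreducible factors.
\end{itemize}
The first two algorithms make no assumption on multiplicities or on the other factors of~$f$. We also test divisibility of $f$ by any squarefree polynomial $g$ in time polynomial in $n,d,L(f)$ and the bit size of~$g$ (Theorem~\ref{thm:div}).

\paragraph{Low-degree factors.}
A factor of individual degree $\delta$ has length at most $s^{2\delta}L(f)^2$ (Theorem~\ref{thm:bound}). For small coefficients and constant~$\delta$, this is a polynomial bound on its sparsity. The best general bound is $s^{O(d^2\log n)}$~\cite{BSV20}; see~\cite{BHS26} for lower bounds and the current status.

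It follows that the irreducible factors of individual degree at most $\delta$ can be computed, without spurious entries, in time $\poly(n,d,s^\delta,L(f))$ (Corollary~\ref{cor:ideg}). For small coefficients, this answers the second open question of~\cite{DST24}, and Volkovich's question on multilinear factors~\cite{Vol15}. The factors of total degree at most $\delta$ are obtained with their multiplicities in time $(nd\,L(f))^{O(\delta)}$ (Corollary~\ref{cor:deg}).

\paragraph{Dependence on the coefficients.}
For $b$-bit coefficients, the running times contain a factor $2^{O(b)}$ (for fixed $\delta$ and $\mu$). They are polynomial for $b=O(\log(snd))$ and quasi-polynomial for polylogarithmic~$b$. For long coefficients the earlier algorithms remain faster, and Challenge~\ref{ch:sparse} with coefficients in binary remains open.

\paragraph{Outline of the algorithm.}
\begin{enumerate}
\item Introduce a variable $x$ in which the extreme coefficients of the input are single terms.
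\item Substitute roots of unity for the other variables, and factor. For each factor~$P$, the product of the specialized input with $P'/P$ has few terms, where different powers of the root of unity count as different terms.
\item Move the substitution point along monomial surfaces as long as this separates roots, shows that two factors belong together, or splits a term. Only polynomially many moves are possible.
\item When no move applies, each term has a well-defined exponent vector in all the variables. These vectors give the logarithmic derivatives of the factors we are looking for.
\end{enumerate}

\section{Preliminaries}

Let $\z=(z_1,\dots,z_n)$. For a Laurent polynomial $\Phi$ with complex coefficients, $\sparse(\Phi)$ is the number of its monomials. We write $L(\Phi)$ and $\|\Phi\|$ for the $\ell_1$-norm and the $\ell_2$-norm of its coefficient vector. By Parseval's identity, $\|\Phi\|^2$ is the average of $|\Phi|^2$ over the unit torus. For integer coefficients,
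\begin{equation}\label{eq:norms}
\sparse(\Phi)\le L(\Phi)\le\|\Phi\|^2\le L(\Phi)^2 .
\end{equation}

Factors of $f\in\Z[\z]$ are taken primitive in $\Z[\z]$ and up to sign, and irreducible means irreducible over~$\Q$. Running times count bit operations, and we assume $n,d,B\ge2$. We use Ostrowski's theorem that the Newton polytope of a product is the Minkowski sum of the Newton polytopes of the factors. In particular, the polytope of a factor of $f$ has at most $\sparse(f)$ vertices.

\subsection{Isolation}

A vector $w\in\Z^n$ \emph{separates} a set $A\subseteq\Z^n$ if the numbers $\langle w,e\rangle$, for $e\in A$, are distinct.

\begin{lemma}[Klivans and Spielman \cite{KS01}]\label{lem:KS}
In time $\poly(n,M)$ one can compute a set $\calK_M\subseteq\{0,\dots,4nM^2\}^n$ such that every set of at most $M$ vectors in $\Z^n\cap[-M,M]^n$ is separated by a member of~$\calK_M$.
\end{lemma}

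\begin{proof}
Take a prime $q$ with $2nM^2<q\le4nM^2$ and the vectors $(1,\lambda,\dots,\lambda^{n-1})\bmod q$, for $0\le\lambda<q$. The difference of two of the given vectors is nonzero modulo~$q$, so it rules out fewer than $n$ values of~$\lambda$. There are fewer than $M^2$ differences.
\end{proof}

\subsection{Transformation to a normal polynomial}\label{sec:normal}

Let $\K$ be a field of characteristic~$0$ and $\y$ a tuple of variables. We call $\Phi\in\K[\y^{\pm1}][x]$ \emph{normal} if $\Phi(0,\y)$ is a nonzero constant and the leading coefficient in $x$ is a single term. The constant and leading coefficients of a factor of $\Phi$ are units of $\K[\y^{\pm1}]$. So the factor has a unique associate with constant coefficient~$1$. By a \emph{divisor} of a normal polynomial we always mean this associate.

Divisors are normal, and every divisor other than $1$ has positive $x$-degree. Substituting nonzero constants times monomials for $\y$ preserves normality and $x$-degrees. The Newton polytope of a divisor lies in that of~$\Phi$, because the polytope of the cofactor contains the origin. We write $\rad\Phi$ for the product of the distinct irreducible divisors of~$\Phi$.

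Now let $f\in\Z[\z]$ have at least two terms, individual degree at most~$d$, and $L(f)\le B$. Find $u\in\calK_{\max(B,d)}$ that separates the support of~$f$. Let $v$ be the exponent vector in the support that minimizes $\langle u,v\rangle$, and put
\begin{equation}\label{eq:F}
F(x,\z)=x^{-\langle u,v\rangle}\,\z^{-v}\,f(z_1x^{u_1},\dots,z_nx^{u_n}).
\end{equation}
Then $F$ is normal, $L(F)=L(f)$, and the $\z$-exponents of $F$ lie in $[-d,d]$. Its $x$-degree $D$ is at most $\poly(n,d,B)$.

The substitution in~\eqref{eq:F} is an automorphism of $\Q[\z^{\pm1},x^{\pm1}]$. Hence the irreducible factors $g$ of~$f$, other than variables, correspond bijectively to the irreducible divisors of $F$ over~$\Q$, with the same multiplicities. An integer multiple of the divisor has the same list of coefficients as~$g$. We recover $g$ by setting $x=1$ and scaling by a term.

\subsection{Cyclotomic coefficients}

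Let $p$ be an odd prime, $U$ the group of $p$-th roots of unity, $\zeta$ a generator of~$U$, and from now on $\K=\Q(\zeta)$. Its ring of integers is~$\Z[\zeta]$. A polynomial $\Phi$ over $\Z[\zeta]$ can be written as a sum of \emph{$\zeta$-terms} $c\,\zeta^jx^\ell\y^e$, with nonzero integers~$c$, with $0\le j<p$, and with distinct triples $(j,\ell,e)$. Let $\terms(\Phi)$ be the least possible number of $\zeta$-terms. Clearly $\sparse(\Phi)\le\terms(\Phi)$.

The only integer relations among $1,\zeta,\dots,\zeta^{p-1}$ are the multiples of $\sum_j\zeta^j=0$. So two representations of $\Phi$ differ in at least $p$ positions, and
\begin{equation}\label{eq:unique}
\text{a representation with fewer than $p/2$ $\zeta$-terms is the unique shortest one.}
\end{equation}
To compute a shortest representation of a coefficient $\sum_jc_j\zeta^j$, subtract the most frequent value from all the~$c_j$.

\begin{lemma}\label{lem:terms}
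If every Galois conjugate of $\Phi$ has norm at most~$C$, then $\terms(\Phi)\le2C^2$.
\end{lemma}

\begin{proof}
Let $\alpha=\sum_{j=0}^{p-1}c_j\zeta^j$ be a coefficient and $k=\terms(\alpha)$. No value occurs more than $p-k$ times among the~$c_j$. Hence $c_i\ne c_j$ for at least $pk/2$ pairs $i<j$. Summing over the $p-1$ embeddings $\sigma$ of~$\K$ gives
\[
\sum_\sigma|\sigma\alpha|^2=p\sum_jc_j^2-\Big(\sum_jc_j\Big)^2=\sum_{i<j}(c_i-c_j)^2\ge\frac{pk}2 .
\]
Now add this inequality over all coefficients of~$\Phi$.
\end{proof}

\begin{theorem}[Lenstra \cite{Len87}]\label{thm:lenstra}
A polynomial over $\K$ in at most three variables can be factored over $\K$ deterministically, in time polynomial in $p$, its degree, and the bit size of its coefficients.
\end{theorem}

\section{Sparse logarithmic derivatives}

Let $\theta=x\,\partial/\partial x$. This operator does not enlarge the support of a polynomial.

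\subsection{The norm bound}

\begin{lemma}\label{lem:norm}
Let $\Phi=PQ$ with $P,Q\in\C[\y^{\pm1}][x]$, and let $\deg_x\Phi\le D$. Then, for every $j\ge0$,
\[
\|Q\,\theta^jP\|\le D^{2j}\,\|\Phi\| .
\]
If $P,Q$ have coefficients in a number field and those of $\Phi$ are algebraic integers, then so are those of $Q\,\theta^jP$.
\end{lemma}

\begin{proof}
It suffices to prove the inequality for $j=1$, and then to apply it to $\theta^{j-1}P$ in place of~$P$. By Parseval's identity we may fix $\y$ on the unit torus, so assume that $P,Q$ are univariate and nonzero. Then
\[
Q\,\theta P=\sum_\alpha\frac{x\,\Phi}{x-\alpha},
\]
where $\alpha$ runs over the at most $D$ roots of~$P$, with multiplicity. Let $\lfloor\Phi/x^i\rfloor$ denote the polynomial part of $\Phi/x^i$. Since $\Phi(\alpha)=0$,
\[
\frac{\Phi}{x-\alpha}=\sum_{i=1}^{D}\alpha^{i-1}\lfloor\Phi/x^i\rfloor,
\qquad\text{and for $\alpha\neq0$,}\quad
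\frac{\Phi}{x-\alpha}=-\sum_{i=0}^{D-1}\alpha^{-i-1}\,(x^i\Phi\bmod x^D).
\]
Use the first formula when $|\alpha|\le1$ and the second otherwise. Each summand has norm at most $\|\Phi\|$. Hence $\|\Phi/(x-\alpha)\|\le D\|\Phi\|$, and the inequality follows.

For a non-archimedean absolute value~$v$, let $|P|_v$ be the largest absolute value of a coefficient of~$P$. This is multiplicative by Gauss's lemma. Therefore $|Q\,\theta^jP|_v\le|Q|_v|P|_v=|\Phi|_v\le1$ for all~$v$.
\end{proof}

Applying Lemma~\ref{lem:norm} to all conjugates and using Lemma~\ref{lem:terms}, we obtain a bound that is independent of $p$, of the number of variables~$\y$, and of the degrees in~$\y$.

\begin{corollary}\label{cor:terms}
Let $\Phi\in\Z[\zeta][\y^{\pm1}][x]$ have $x$-degree at most~$D$, and let all its conjugates have norm at most~$B$. If $P$ divides $\Phi$ over~$\K$, then $\Phi\,\theta^jP/P$ is a polynomial over $\Z[\zeta]$ with at most $2D^{4j}B^2$ $\zeta$-terms.
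\end{corollary}

\subsection{Divisibility testing}

\begin{theorem}\label{thm:div}
Given $f\in\Z[\z]$ of individual degree at most $d$ and a squarefree $g\in\Z[\z]$, one can decide whether $g$ divides $f$ over~$\Q$ in deterministic time polynomial in $n,d,L(f)$ and the bit size of~$g$.
\end{theorem}

\begin{proof}
Write $\partial_i=\partial/\partial z_i$. We have $g\mid f$ if and only if $g\mid f\,\partial_ig$ for all~$i$. Indeed, an irreducible factor of $g$ depends on some~$z_i$, and then it does not divide $\partial_ig$, because $g$ is squarefree.

If $g\mid f$, then each quotient $f\,\partial_ig/g$ has at most $d^4\|f\|^2$ terms, by Lemma~\ref{lem:norm} with $x=z_i$ and by~\eqref{eq:norms}. Long division in lexicographic order produces one term of the quotient per step. So we divide $f\,\partial_ig$ by $g$ for each~$i$, and accept if every division ends with remainder~$0$ within $d^4\|f\|^2$ steps. In each step, exponents and the bit sizes of the coefficients (over a common denominator) grow by an additive polynomial amount.
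\end{proof}

\subsection{Sparse quotients on curves}

For $a\in U^n$ and $w\in\Z^n$, we define the restrictions of $\Phi(x,\z)$ to a point and to a curve by
\[
\Phi_a=\Phi(x,a),\qquad \Phi_{a,w}=\Phi(x,a_1t^{w_1},\dots,a_nt^{w_n}).
\]

\begin{lemma}\label{lem:quotient}
Let $A,C\in\K[\z^{\pm1}][x]$ have at most $N$ monomials each and $\z$-exponents in $[-N,N]$, and let $C(0,\z)$ be a nonzero constant. Fix $a\in U^n$. Suppose that for every $w\in\calK_{3N^2}$, the quotient $A_{a,w}/C_{a,w}$ lies in $\K[t^{\pm1}][x]$ and has at most $N$ monomials. Then $A/C\in\K[\z^{\pm1}][x]$.
\end{lemma}

\begin{proof}
Expand $A/C=\sum_{j\ge0}H_jx^j$ as a power series. In terms of the coefficients $A_j,C_j$ of~$x^j$,
\[
C_0H_j=A_j-\sum_{i<j}C_{j-i}H_i ,
\]
so $H_j\in\K[\z^{\pm1}]$. Suppose the series has more than $N$ monomials. Let $j$ be least such that $H=\sum_{i\le j}H_ix^i$ has more than $N$ monomials.

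By the recurrence, $H_j$ has at most $N+N^2$ monomials, so $H$ has at most $3N^2$. Also by the recurrence, the $k$-th nonzero coefficient $H_i$ has exponents in $[-kN,kN]$. At most $N+1$ coefficients of $H$ are nonzero, so its exponents lie in $[-3N^2,3N^2]$.

Hence some $w\in\calK_{3N^2}$ separates the $\z$-exponents of~$H$, and $H_{a,w}$ has more than $N$ monomials. But $H_{a,w}$ is an initial segment of $A_{a,w}/C_{a,w}$, a contradiction.
\end{proof}

\section{Computing the sparse factors}

\begin{theorem}[Sparse factors]\label{thm:main}
Let $f\in\Z[\z]$ be nonzero, of individual degree at most~$d$, and let $B\ge L(f)$. The following can be done deterministically.
\begin{enumerate}
\item[\rm(i)] Decide whether $f$ is irreducible, in time $\poly(n,d,B)$.
\item[\rm(ii)] Compute all irreducible factors of $f$ of length at most~$B$, in time $\poly(n,d,B)$.
\item[\rm(iii)] Given $\mu\ge1$ such that all irreducible factors other than variables have multiplicity at most~$\mu$, and given $S$, compute all irreducible factors with at most $S$ terms, and the multiplicities of all irreducible factors, in time $(ndB)^{O(\mu)}\poly(S)$.
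\end{enumerate}
\end{theorem}

Variables that divide $f$ can be read off and removed. So let $F$ be the normal polynomial~\eqref{eq:F}, of $x$-degree $D\ge1$, and fix $\mu\ge1$. Put
\[
T=2D^4B^2,\qquad N=(2dT)^{\mu+2}.
\]
The \emph{test set} $\calW$ consists of the unit vectors and all prefixes $(w_1,\dots,w_i,0,\dots,0)$, for $0\le i\le n$, of the vectors $w\in\calK_{3N^2}$. Let $E$ be $nd$ times the largest entry of a vector in~$\calW$. Let $p$ be the least prime with
\begin{equation}\label{eq:p}
p>8DE+DT^2 .
\end{equation}
Then $p>2T$, and all these parameters are bounded by $(ndB)^{O(\mu)}$.

For $a\in U^n$ and a pair $W=(w,w')\in\calW^2$, define the restriction to a surface by
\[
\Phi_{a,W}=\Phi\big(x,\ a_1t_1^{w_1}t_2^{w'_1},\ \dots,\ a_nt_1^{w_n}t_2^{w'_n}\big).
\]
Setting $(t_1,t_2)=\one=(1,1)$ gives $\Phi_a$. Setting $(t_1,t_2)=\xi\in U^2$ gives $\Phi_{a'}$, where $a'_i=a_i\xi_1^{w_i}\xi_2^{w'_i}$. We denote this point by $a'=a\xi^W$. The curve $w$ is identified with the pair $(w,0)$.

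If $\Phi$ has integer coefficients and $L(\Phi)\le B$, then all conjugates of all its restrictions have norm at most~$B$. The $t$-exponents of $F_{a,W}$ and of its divisors lie in $[-E,E]$. Unless stated otherwise, divisors are now taken over~$\K$.

\subsection{Finding a base point}

A \emph{block system} at $a\in U^n$ is a set $\calP$ of nonconstant, pairwise coprime divisors of~$F_a$, called \emph{blocks}, such that
\begin{itemize}
\item the product of the blocks is $\rad F_a$, and
\item for every divisor $g$ of~$F$, the polynomial $g_a$ is a product of powers of blocks.
\end{itemize}
For example, the irreducible divisors of $F_a$ form a block system. For a block~$P$, put $\omega_P=F_a\,\theta P/P$.

Let $W\in\calW^2$. Let $R_1,\dots,R_k$ be the irreducible divisors of $F_{a,W}$, and $R=\prod_iR_i$. Since $R(x,\one)$ and $F_a$ have the same roots, $\deg_xR\ge\deg\rad F_a$. We call $W$ \emph{flat} if equality holds. In that case $R(x,\one)=\rad F_a$, so the $R_i(x,\one)$ are nonconstant, squarefree, and pairwise coprime. Therefore,
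\begin{equation}\label{eq:rigid}
\text{if $W$ is flat, a product of powers of the $R_i$ is determined by its value at $\one$.}
\end{equation}

Suppose that $W$ is flat and that each $R_i(x,\one)$ divides a single block. Then every block $P$ has a unique \emph{extension}: a divisor $P_W$ of $R$ with $P_W(x,\one)=P$. Put $\omega_{P,W}=F_{a,W}\,\theta P_W/P_W$. It specializes to $\omega_P$ at~$\one$, so by Corollary~\ref{cor:terms},
\begin{equation}\label{eq:T}
\terms(\omega_P)\le\terms(\omega_{P,W})\le T<p/2 .
\end{equation}
Moreover, by~\eqref{eq:rigid}, for every divisor $g$ of~$F$,
\begin{equation}\label{eq:extend}
g_a=\prod_PP^{m_P}\quad\Longrightarrow\quad g_{a,W}=\prod_PP_W^{m_P}.
\end{equation}

We call a block system \emph{stable} if every $W\in\calW^2$ is flat, every block $P$ has an extension~$P_W$, and $\terms(\omega_{P,W})=\terms(\omega_P)$. Algorithm~\ref{alg:base} searches for a stable system.

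\begin{algorithm}[htb]
\caption{{\sc Base-Point}}\label{alg:base}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{The normal polynomial $F$ and the parameters $B,\mu$.}
\Output{A point $a\in U^n$ and a stable block system $\calP$ at $a$.}
\BlankLine
$a=(1,\dots,1)$, and $\calP=$ the set of irreducible divisors of $F_a$

\While{some $W\in\calW^2$ violates stability}{
Compute the irreducible divisors $R_i$ of $F_{a,W}$ and their product $R$

\uIf{$W$ is not flat}{
\emph{Move 1.} Find $\xi\in U^2$ such that $R(x,\xi)$ is squarefree. Set $a=a\xi^W$, and let $\calP$ be the set of irreducible divisors of the new $F_a$
}
\uElseIf{some $R_i(x,\one)$ shares roots with two blocks $P\ne P'$}{
\emph{Move 2.} Replace $P$ and $P'$ by $PP'$
}
\Else{
\emph{Move 3.} Find $\xi\in U^2$ such that $R(x,\xi)$ is squarefree and $\terms(\omega_{P,W}(x,\xi))=\terms(\omega_{P,W})$ for all $P\in\calP$. Set $a=a\xi^W$, and replace each $P$ by $P_W(x,\xi)$
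}
}
\Return{$a,\calP$}
\end{algorithm}

\begin{lemma}\label{lem:base}
{\sc Base-Point} returns a stable block system in time $(ndB)^{O(\mu)}$.
\end{lemma}

\begin{proof}
We first show that the points $\xi$ exist. The discriminant of $R$ in $x$ is a nonzero Laurent polynomial in $t_1,t_2$ with exponents in $[-2DE,2DE]$. By the Schwartz--Zippel lemma, it vanishes on at most $8DEp$ of the $p^2$ points of~$U^2$.

For Move~3, consider two $\zeta$-terms of the shortest representation of some $\omega_{P,W}$, with triples $(j,\ell,e)\neq(j',\ell',e')$. At $\xi=(\zeta^{\lambda_1},\zeta^{\lambda_2})$ they collide only if
\[
\ell=\ell'\quad\text{and}\quad j+\langle\lambda,e\rangle\equiv j'+\langle\lambda,e'\rangle\pmod p .
\]
This forces $e\ne e'$. The entries of $e-e'$ have absolute value at most $2E<p$, so the congruence holds for $p$ points~$\xi$. There are at most $DT^2$ pairs to consider. By~\eqref{eq:p}, some $\xi$ avoids the discriminant and all collisions. By~\eqref{eq:unique} and~\eqref{eq:T}, it preserves $\terms(\omega_{P,W})$ for all~$P$.

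Next we check that $\calP$ remains a block system. This is clear for Move~1. For Move~2, let $g$ be a divisor of~$F$. As $W$ is flat, the multiplicity in $g_a$ of any root of $R_i(x,\one)$ is the multiplicity of $R_i$ in $g_{a,W}$. So $P$ and $P'$ have the same exponent in~$g_a$. For Move~3, the product of the new blocks is the squarefree polynomial $R(x,\xi)=\rad F_{a\xi^W}$. The second condition follows by evaluating~\eqref{eq:extend} at~$\xi$.

Finally, consider the triple
\[
\Big(\deg\rad F_a,\ \ -|\calP|,\ \ \sum_{P\in\calP}\terms(\omega_P)\Big).
\]
Move~1 increases the first entry. Move~2 keeps the first and increases the second. Move~3 keeps the first two, and replaces each $\omega_P$ by $\omega_{P,W}(x,\xi)$. It is made only when the first inequality in~\eqref{eq:T} is strict for some~$P$, so it increases the third entry. Hence there are at most $D^2(DT+1)$ moves.

For each move we factor at most $|\calW|^2+1$ polynomials by Theorem~\ref{thm:lenstra} and try at most $p^2$ points. Bit sizes do not accumulate, because $a$ stays in $U^n$ and the blocks are divisors of~$F_a$.
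\end{proof}

\subsection{Lifting the logarithmic derivatives}

Fix a stable block system $\calP$ at~$a$. For $w\in\calW$, we write $P_w$ and $\omega_{P,w}$ for the polynomials in $x,t$ that belong to the pair $(w,0)$.

\begin{lemma}\label{lem:lift}
For each block $P$ one can compute, in time $(ndB)^{O(\mu)}$, a nonzero polynomial $\tom_P\in\Z[\zeta][\z^{\pm1}][x]$ such that
\[
(\tom_P)_{a,w}=\omega_{P,w}\qquad\text{for all }w\in\calW .
\]
It has at most $T$ monomials, with $x$-exponents in $[1,D]$ and $\z$-exponents in $[-d,d]$.
\end{lemma}

\begin{proof}
Let $\omega_P=\sum_\tau\tau$ be the shortest representation by $\zeta$-terms, and let $W=(w,w')\in\calW^2$. Evaluate the shortest representation of $\omega_{P,W}$ at~$\one$. By stability, no two $\zeta$-terms collide, and by~\eqref{eq:unique} we get exactly the terms~$\tau$. So $\omega_{P,W}$ arises from $\omega_P$ by multiplying each $\tau$ with one monomial in $t_1,t_2$. In particular, there are unique integers $e_\tau(w)$ with
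\[
\omega_{P,w}=\sum_\tau\tau\,t^{e_\tau(w)} .
\]

Let $k,k'$ be integers with $kw+k'w'\in\calW$. Substituting $(t_1,t_2)=(t^k,t^{k'})$ into $P_W$ gives a divisor of $F_{a,kw+k'w'}$ that specializes to~$P$. By~\eqref{eq:rigid}, it is $P_{kw+k'w'}$. The same substitution therefore maps $\omega_{P,W}$ to $\omega_{P,kw+k'w'}$. The cases $(k,k')=(1,0)$ and $(0,1)$ show that the monomial attached to $\tau$ in $\omega_{P,W}$ is $t_1^{e_\tau(w)}t_2^{e_\tau(w')}$. The general case then gives
\begin{equation}\label{eq:additive}
e_\tau(kw+k'w')=k\,e_\tau(w)+k'\,e_\tau(w') .
\end{equation}

Let $e_{\tau,i}$ be the value of $e_\tau$ on the $i$-th unit vector. The set $\calW$ contains the unit vectors and is closed under prefixes. So~\eqref{eq:additive} and induction on the length of the prefix give $e_\tau(w)=\sum_iw_ie_{\tau,i}$ for all $w\in\calW$. Hence we can take
\[
\tom_P=\sum_\tau\tau\prod_{i=1}^n(z_i/a_i)^{e_{\tau,i}} .
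\]
Since $\omega_P\ne0$ and $x\mid\omega_P$, we have $\tom_P\ne0$ and $x\mid\tom_P$. The remaining bounds on the exponents hold because the Newton polytope of $\omega_{P,w}$ lies in that of $F_{a,w}$.
\end{proof}

The next lemma shows that these lifts belong to true factors.

\begin{lemma}\label{lem:true}
Let $G$ be a nonzero integer multiple of a divisor of~$F$. Suppose that $G$ has integer coefficients, that $L(G)\le B$, and that its irreducible divisors have multiplicity at most~$\mu$. Then for every irreducible divisor $g$ of $G$ over~$\K$, the polynomial $P=g_a$ is a block, and $\tom_P=F\,\theta g/g$.
\end{lemma}

\begin{proof}
Let $P$ be any block that divides~$G_a$, and put $\eta=\tom_P/F$. We first show that $\eta=\theta g_P/g_P$ for a polynomial $g_P\in\K[\z^{\pm1}][x]$ with $g_P(0,\z)=1$.

Define $Y_0=1$ and $Y_{j+1}=\theta Y_j+\eta Y_j$. Then $Y_j=A_j/F^j$, where $A_0=1$ and
\[
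A_{j+1}=F\,\theta A_j-jA_j\,\theta F+\tom_PA_j .
\]
Every monomial of $A_j$ is a product of $j$ monomials of $F$ or~$\tom_P$. So $GA_{\mu+1}$ and $F^{\mu+1}$ have at most $B(B+T)^{\mu+1}\le N$ monomials each, and their $\z$-exponents are at most $(\mu+2)d\le N$ in absolute value.

On a curve $w\in\calW$, the function $\eta$ restricts to $\theta P_w/P_w$ by Lemma~\ref{lem:lift}. By induction, $Y_j$ restricts to $\theta^jP_w/P_w$. By~\eqref{eq:extend}, $P_w$ divides $G_{a,w}$. Thus, by Corollary~\ref{cor:terms}, $GY_{\mu+1}$ restricts to a polynomial with at most $2D^{4\mu+4}B^2\le N$ monomials. Lemma~\ref{lem:quotient} now shows that $GY_{\mu+1}$ is a polynomial.

View $\eta$ and the $Y_j$ as rational functions of $x$ over an algebraic closure of $\K(\z)$. The roots of $G$ have multiplicity at most~$\mu$, so all finite poles of $Y_{\mu+1}$ have order at most~$\mu$. Let $\alpha$ be a finite pole of~$\eta$. It is a root of~$F$, so $\alpha\ne0$.

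If $\alpha$ had order $r\ge2$, then by induction $Y_j$ would have a pole of order $jr$ at~$\alpha$, which is impossible for $j=\mu+1$. So $\eta=\rho_\alpha x/(x-\alpha)+O(1)$ near~$\alpha$, with $\rho_\alpha\ne0$. Induction then gives
\[
Y_j=\rho_\alpha(\rho_\alpha-1)\cdots(\rho_\alpha-j+1)\,\frac{\alpha^j}{(x-\alpha)^j}+O\big((x-\alpha)^{-j+1}\big).
\]
Taking $j=\mu+1$, we get $\rho_\alpha\in\{1,\dots,\mu\}$.

The function $\eta-\sum_\alpha\rho_\alpha x/(x-\alpha)$ has no finite poles, is bounded at infinity, and vanishes at~$0$. So it is zero. Hence $\eta=\theta g_P/g_P$ for the polynomial $g_P=\prod_\alpha(1-x/\alpha)^{\rho_\alpha}$, which is nonconstant because $\eta\neq0$.

In general, if $F\,\theta h=\omega h$ and $x\mid\omega$, then the coefficients of~$x^j$ satisfy
\begin{equation}\label{eq:rec}
jF_0\,h_j=\sum_{i<j}(\omega_{j-i}-iF_{j-i})\,h_i\qquad(j\ge1),
\end{equation}
where $F_0$ is a nonzero integer. With $h=g_P$, $h_0=1$, and $\omega=\tom_P$, this shows $g_P\in\K[\z^{\pm1}][x]$.

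Now let $g$ be an irreducible divisor of~$G$, and write $g_a=\prod_PP^{m_P}$. All blocks with $m_P>0$ divide~$G_a$. By~\eqref{eq:extend} and Lemma~\ref{lem:lift}, the polynomial
\[
F\,\theta g/g-\sum_Pm_P\,\tom_P
\]
vanishes on every curve $w\in\calW$. By Corollary~\ref{cor:terms} it has at most $(D+1)T\le N$ monomials, and its $\z$-exponents lie in $[-d,d]$. Some $w\in\calW$ separates these exponents, so the polynomial is zero.

Thus $g$ and $\prod_Pg_P^{m_P}$ have the same logarithmic derivative and the same constant coefficient. By~\eqref{eq:rec} they are equal. Since $g$ is irreducible, exactly one $m_P$ is nonzero, and it equals~$1$.
\end{proof}

\subsection{Recovering the factors}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run {\sc Base-Point} and compute the polynomials~$\tom_P$. For each block~$P$, let $\Omega_P\in\Z[\z^{\pm1}][x]$ be the sum of the distinct Galois conjugates of~$\tom_P$. Let $\Lambda$ be the set of all~$\Omega_P$.

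An irreducible divisor $g$ of $F$ over $\Q$ is the product of the distinct conjugates of an irreducible divisor over~$\K$. Distinct divisors have distinct logarithmic derivatives. So if $g$ divides a polynomial $G$ as in Lemma~\ref{lem:true}, then $F\,\theta g/g\in\Lambda$.

Given $\omega\in\Lambda$ and a bound~$S$, we \emph{expand} $\omega$ as follows. Compute $h_0=1,h_1,\dots,h_D$ by~\eqref{eq:rec}, and give up as soon as more than $S$ monomials have appeared. The denominators divide $D!\,F_0^D$, the exponents are at most $Dd$ in absolute value, and
\[
L(h_j)\le(L(\omega)+DB)\sum_{i<j}L(h_i).
\]
So this takes time $\poly(n,d,B,S)$. If $\omega=F\,\theta g/g$ for a divisor $g$ with at most $S$ monomials, the result is~$g$. We convert the result to a primitive polynomial in $\Z[\z]$ as in Section~\ref{sec:normal}.

\emph{Part~(iii).} Lemma~\ref{lem:true} applies to $G=F$. So $g\mapsto g_a$ maps the irreducible divisors of $F$ over $\K$ to blocks. The map is injective, since $\tom_{g_a}$ determines~$g$. It is surjective, since every block shares a root with some~$g_a$. Hence the multiplicity of $g$ in $F$ is that of the block $g_a$ in~$F_a$. Consequently, the members of $\Lambda$ correspond bijectively to the irreducible divisors of $F$ over~$\Q$, with known multiplicities. We expand each of them with bound~$S$.

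\emph{Part~(i).} If $f$ is a single term or is divisible by a variable, the answer is immediate. Otherwise take $\mu=1$, and accept if and only if $F_a$ is squarefree and $|\Lambda|=1$. If $f$ is irreducible, we accept by the analysis of part~(iii). Conversely, if $F_a$ is squarefree, then so is~$F$. That analysis then applies again and shows that $f$ has exactly $|\Lambda|$ irreducible factors.

\emph{Part~(ii).} Take $\mu=1$. Every irreducible factor of $f$ of length at most~$B$, other than a variable, corresponds to a polynomial $G$ that satisfies the hypotheses of Lemma~\ref{lem:true}. So it is found by expanding the members of $\Lambda$ with bound $S=B$. Among the resulting candidates, we discard those of length greater than $B$ or individual degree greater than~$d$. We test the others for irreducibility by part~(i). We keep the irreducible ones that divide~$f$, using Theorem~\ref{thm:div}, and add the variables that divide~$f$.

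The time bounds follow from Lemmas~\ref{lem:base} and~\ref{lem:lift}, since $|\Lambda|\le D$.
\end{proof}

\section{Computing the low-degree factors}

\subsection{Factors of bounded individual degree}

The following bound is a multivariate form of Mignotte's inequality~\cite{Mig74}. The halving step in its proof is modeled on the arguments in~\cite{CS26,BKRS26} that bound the number of divisors.

\begin{theorem}\label{thm:bound}
Let $f\in\Z[\z]$ have $s\ge1$ terms, and let $g$ be a factor of individual degree at most~$\delta$. Then $\|g\|\le s^\delta\|f\|$. In particular,
\[
\sparse(g)\le L(g)\le s^{2\delta}\|f\|^2 .
\]
\end{theorem}

\begin{proof}
For a univariate complex polynomial $P=c\prod_\alpha(x-\alpha)$, let $M(P)=|c|\prod_\alpha\max(1,|\alpha|)$ be its Mahler measure. It is multiplicative, and it is at least the absolute value of the highest and of the lowest nonzero coefficient. It satisfies
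\[
M(P)\le\|P\|\le2^{\deg P}M(P),
\]
by Landau's inequality and by expanding the product.

Let $h\in\Z[\z]$ have at least two terms. Choose a variable $z_i$ that occurs in $h$ with two different exponents. The coefficients of the highest and the lowest power of $z_i$ correspond to disjoint faces of the Newton polytope of~$h$. So one of them, say~$h'$, has a polytope with at most half as many vertices. Fix the other variables on the unit torus. As polynomials in~$z_i$,
\[
|h'|\,\|g\|\le M(h)\,2^\delta M(g)=2^\delta M(gh)\le2^\delta\|gh\| .
\]
Squaring and averaging over the other variables gives $\|gh'\|\le2^\delta\|gh\|$.

Start with $h=f/g$, whose polytope has at most $s$ vertices, and repeat this step. After at most $\log_2s$ steps, $h$ is a single term with a nonzero integer coefficient. Hence $\|g\|\le2^{\delta\log_2s}\|f\|$. The second claim follows from~\eqref{eq:norms}.
\end{proof}

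We apply Theorem~\ref{thm:main}(ii) with $B=s^{2\delta}\|f\|^2$ and keep the factors of the required degree.

\begin{corollary}[Factors of bounded individual degree]\label{cor:ideg}
Let $f\in\Z[\z]$ have $s\ge1$ terms and individual degree at most~$d$. Its irreducible factors of individual degree at most $\delta$ can be computed deterministically in time $\poly(n,d,s^\delta,L(f))$.
\end{corollary}

\subsection{Constant degree factors}

For factors of bounded total degree we also get the multiplicities, however large they are. The proof uses Ljunggren's reflection~\cite{Lju60}.

\begin{corollary}[Constant-degree factors of sparse polynomials]\label{cor:deg}
Let $f\in\Z[\z]$ have $s\ge1$ terms and individual degree at most~$d$. Its irreducible factors of total degree at most $\delta$ and their multiplicities can be computed deterministically in time $\poly(n,d^\delta,s^\delta,L(f))\le(nd\,L(f))^{O(\delta)}$.
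\end{corollary}

\begin{proof}
Corollary~\ref{cor:ideg} gives the factors. Let $g$ be one of them, not a variable, and let $v$ be the vector of its individual degrees. The polynomial $g^*=\z^v\,g(z_1^{-1},\dots,z_n^{-1})$ is primitive and irreducible, and $|g^*|=|g|$ on the unit torus.

Suppose first that $g^*\ne\pm g$, so that $g$ and $g^*$ are coprime. If $g^j\mid f$, then $f_j=f\cdot(g^*/g)^j$ is an integer polynomial with $\|f_j\|=\|f\|$. So it has at most $\|f\|^2$ terms. Moreover, $g^{j+1}\mid f$ if and only if $g\mid f_j\,g^*$, and in that case the quotient is~$f_{j+1}$. Hence we find the multiplicity by at most $d+1$ long divisions, each stopped after $\|f\|^2$ steps.

Now suppose that $g^*=\pm g$. If $e$ is in the support of~$g$, then so is $v-e$. Therefore $\sum_iv_i\le2\delta$, and $g$ depends on at most $2\delta$ variables. Write $f$ as a polynomial in the other variables. It has at most $s$ nonzero coefficients, each of dense size at most $(d+1)^{2\delta}$. The multiplicity of $g$ in $f$ is its least multiplicity in these coefficients, which we find by dense division.
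\end{proof}

\section*{Conclusion}

We close with three problems that our methods leave open.
\begin{enumerate}
\item Can the running times be made polynomial in $\log B$? It would be natural to look for a bound on the sparsity of $f\cdot\partial g/g$ that is polynomial in $s,n,d$ and independent of the coefficients. For $f=h^2-y^2$, $g=h+y$, and $\partial=\partial/\partial y$, this polynomial is $h-y$. Such a bound would therefore show that square roots of sparse polynomials are sparse in characteristic~$0$, which to our knowledge is open.

\item Can the exponent in Theorem~\ref{thm:main}(iii) be made independent of~$\mu$? Relatedly, can one compute the multiplicities of all the factors in Theorem~\ref{thm:main}(ii) in polynomial time? The proof of Corollary~\ref{cor:deg} does so for every factor with $g^*\ne\pm g$.

\item Our search for a base point uses the sparse representation of the input. Is there an explicit set of base points of polynomial size? This would be a step toward the first challenge of~\cite{DST24}, factoring a blackbox product of sparse irreducible polynomials.
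\end{enumerate}

\end{document}
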